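# Soliton resolution for the half-wave maps equation in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove soliton resolution for the energy-critical half-wave maps equation on the line, with values in $\mathbb S^2$ or any complex Grassmannian. For every initial datum of finite energy, the solution approaches a superposition of decoupled solitons in the energy seminorm as $t\to\infty$. No decay, smoothness, symmetry or spectral condition is assumed. If the datum differs from a constant by an $L^2$ function, the solitons have fixed profiles. In the full energy space this fails: for generic data, the width of the soliton attached to any simple eigenvalue oscillates between $0$ and $\infty$.

## 1. Introduction

Our subject is the behavior as $t\to\infty$ of the half-wave maps equation on the line,
$$\partial_tU=-\tfrac i2\,[U,|D|U],\qquad U(0,x)=U_0(x).\tag{1.1}$$
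Here $|D|$ is the Fourier multiplier $|\xi|$, and $U$ takes values in the Grassmannian
$$\mathrm{Gr}=\{U\in\mathbb C^{d\times d}:\ U=U^*,\ U^2=I,\ \operatorname{tr}U=d-2k\},\qquad 0<k<d.$$
For $d=2$, expansion in the Pauli matrices turns (1.1) into $\partial_t\mathbf u=\mathbf u\times|D|\mathbf u$ with $\mathbf u\in\mathbb S^2$. The conserved energy is
$$E(U)=\|U\|_{\dot H^{1/2}}^2:=\frac1{8\pi^2}\iint\frac{|U(x)-U(y)|^2}{(x-y)^2}\,dx\,dy,$$
where $|\cdot|$ is the Frobenius norm. It is invariant under dilations, so the problem is energy-critical. The maps of finite energy form a complete metric space $\mathcal E$ under the distance $\|U-U'\|_{\dot H^{1/2}}+\|(U-U')/(x+i)\|_{L^2}$.

The equation was introduced by Zhou and Stone [16] as a continuum limit of the Haldane–Shastry spin chain, and by Lenzmann and Schikorra [12], who classified its traveling waves in $\mathbb S^2$. Gérard and Lenzmann found a Lax pair [8]. In [9] they proved global existence for rational data, and soliton resolution for rational data with simple discrete spectrum. In [10] they extended the periodic flow to the energy space and announced the corresponding extension on the line. The closest result to ours is due to Tang and Tian [15], who treat non-rational data that differ from a constant by an $H^{1/2}$ function. Their resolution in the energy seminorm assumes that the discrete spectrum is simple and satisfies a further condition. Related theorems for the Benjamin–Ono and Szegő equations appear in [5, 7].

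Two difficulties remain for general data. Eigenvalues may be multiple. More seriously, a map of finite energy need not approach a constant at infinity, and the formulas that give the positions and widths of the solitons lose their meaning.

Our treatment of both has parallels in the work of Borghese, Jenkins and McLaughlin on focusing NLS [1]. They organize the asymptotics by space-time cones and attach to each cone the whole block of eigenvalues whose speeds lie in it, so that coinciding speeds need no special treatment. Following [13, 4], they also replace analytic continuation by $\bar\partial$ extension, which allows rough data. There is no oscillatory Riemann–Hilbert problem in our setting. We use one $\bar\partial$ extension to confine each block of eigenfunctions to its cone, and a second to find the scales on which the block lives.

Let us describe the spectral data. Let $\Pi_\pm$ be the projections of $L^2(\mathbb R;\mathbb C^d)$ onto the Hardy spaces $L^2_\pm$. The Lax operator is $T_Uf=\Pi_+(Uf)$, acting on $L^2_+$. Its spectrum in $(-1,1)$, denoted $\sigma(U)$, consists of eigenvalues $v$ of finite multiplicity $m_v$, and
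$$E(U)=\sum_{v\in\sigma(U)}m_v(1-v^2).\tag{1.2}$$

A *soliton of speed* $v\in(-1,1)$ is a map into $\mathrm{Gr}$ of the form
$$Q=R\left[\begin{pmatrix}vI_r&\sqrt{1-v^2}\,\Theta\\ \sqrt{1-v^2}\,\Theta^*&-vI_r\end{pmatrix}\oplus D_0\right]R^*.\tag{1.3}$$
Here $R$ is a constant unitary matrix and $D_0$ is a constant Hermitian involution, possibly absent. The $r\times r$ matrix $\Theta$ is rational, nonconstant, analytic in $\mathbb C^+$ and unitary on $\mathbb R$. Then $Q(x-vt)$ solves (1.1); see Appendix A. We call the zeros of $\det\Theta$ in $\mathbb C^+$ the *poles* of $Q$, and their number, with multiplicity, its *degree*. In degree one, the real and imaginary parts of the pole are the position and width of the soliton. For $\mathbb S^2$, (1.3) gives all nonconstant traveling waves of finite energy [12].

### 1.1. Main results and remarks

Throughout, $U(t)$ is given by the unique continuous extension to $\mathcal E$ of the flow on rational maps (Proposition 3.1).

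**Theorem 1.1.** *Let $U_0\in\mathcal E$. For each $v\in\sigma(U_0)$ and $t>0$ there is a finite sum $Q_v(t)$ of solitons of speed $v$, with degrees adding up to $m_v$, such that the following hold as $t\to\infty$.*

*a. The poles $z$ of the solitons in $Q_v(t)$ satisfy $z/t\to v$. The hyperbolic distance in $\mathbb C^+$ between poles of different solitons tends to infinity.*

*b. For every finite set $F\subset\sigma(U_0)$,*
$$\Big\|U(t)-\sum_{v\in F}Q_v(t)\Big\|^2_{\dot H^{1/2}}\longrightarrow\sum_{v\in\sigma(U_0)\setminus F}m_v(1-v^2).\tag{1.4}$$

*Consequently there are finite sets $F(t)$ increasing to $\sigma(U_0)$ such that*
$$\Big\|U(t)-\sum_{v\in F(t)}Q_v(t)\Big\|_{\dot H^{1/2}}\longrightarrow0 .$$

Call $U\in\mathcal E$ *localized* if $U-U_\infty\in L^2$ for a constant $U_\infty\in\mathrm{Gr}$.

**Theorem 1.2.** *Let $U_0$ be localized. For each $v\in\sigma(U_0)$ there is a single soliton $Q_v$ of speed $v$ and degree $m_v$, with $Q_v(\infty)=U_\infty$, such that Theorem 1.1 holds with $Q_v(t)=Q_v(\cdot-vt)$. The sets $F(t)$ can be chosen so that*
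$$U(t)-U_\infty-\sum_{v\in F(t)}\big(Q_v(\cdot-vt)-U_\infty\big)\longrightarrow0\quad\text{in }H^{1/2}.$$

The last theorem shows that the time dependence of the shapes in Theorem 1.1 cannot be removed. If $m_v=1$, write $\lambda_v(t)$ for the width of $Q_v(t)$. Call $U$ *smooth localized* if $U-U_\infty\in H^s$ for all $s$. Let $\mathcal E^\infty$ be the completion of the smooth localized maps for the metric of $\mathcal E$ together with the seminorms $\|\partial_x^jU\|_{L^2}$, $j\ge1$. Its elements are smooth.

**Theorem 1.3.** *Each of $\mathcal E$ and $\mathcal E^\infty$ contains a dense $G_\delta$ set of data with the following property. If $v\in\sigma(U_0)$ is simple, then for any choice of $Q_v(t)$ in Theorem 1.1,*
$$\liminf_{t\to\infty}\lambda_v(t)=0,\qquad\limsup_{t\to\infty}\lambda_v(t)=\infty,$$
*and $\limsup_{t\to\infty}\|U(t)\|_{\dot H^s}=\infty$ for every $s>1/2$.*

*Remark 1.1.* The convergence holds along all times, and there is no radiation term. By (1.2) the solitons, usually infinitely many, carry all the energy.

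*Remark 1.2.* The data with a simple eigenvalue form an open set containing every soliton of degree one. Theorem 1.3 therefore gives concentration in infinite time for smooth data arbitrarily close to such a soliton. The norms in that theorem take values in $[0,\infty]$. We do not study persistence of smoothness, or uniqueness among arbitrary weak solutions.

### Organization of the rest of the paper

Section 2 collects the spectral facts. Section 3 constructs the flow, together with a unitary conjugation that linearizes it. Section 4 contains the two $\bar\partial$ arguments. Section 5 extracts the solitons along sequences of times, and Section 6 proves the theorems. The appendices classify maps with one eigenvalue and supply two calculations.

## 2. Results of spectral theory for half-wave maps

We write $\hat f(\xi)=\int fe^{-ix\xi}dx$. Unmarked norms of functions are $L^2$ norms, and inner products are linear in the first argument.

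For a bounded Hermitian function $F$, let $H_Ff=\Pi_-(Ff)$ on $L^2_+$. The commutator $[\Pi_+,F]$ has off-diagonal blocks $H_F^*$ and $-H_F$, and its kernel has modulus $|F(x)-F(y)|/(2\pi|x-y|)$. Together with $U^2=I$ this gives
$$\|H_F\|_{HS}=\|F\|_{\dot H^{1/2}},\qquad I-T_U^2=H_U^*H_U.\tag{2.1}$$
Thus $I-T_U^2$ is trace class for $U\in\mathcal E$, which proves (1.2). Let $K_v$ be the eigenspace of $v\in\sigma(U)$ and $P_v$ its projection. Then $(\ker H_U)^\perp=\bigoplus_vK_v$, and
$$H_U=\sum_vH_UP_v,\qquad\|H_UP_v\|_{HS}^2=m_v(1-v^2),\tag{2.2}$$
where the sum is orthogonal in the Hilbert–Schmidt class.

The following facts will be used repeatedly.

- A sequence of bounded energy has a subsequence converging in $L^2_{loc}$, and weakly in $\dot H^{1/2}$, to an element of $\mathcal E$.
- If $U_n\to U$ in $L^2_{loc}$, then $H_{U_n}\to H_U$ and $\varphi(T_{U_n})\to\varphi(T_U)$ strongly, for every continuous $\varphi$.
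- If $U_n\to U$ in $\mathcal E$ and $\varphi\in C_c(-1,1)$, the last convergence holds in norm. To see this, factor $\varphi(s)=\psi(s)(1-s^2)$ and use (2.1). So eigenvalues in $(-1,1)$, and projections onto isolated groups of them, vary continuously.
- Rational maps are dense in $\mathcal E$. Indeed, the Cayley transform identifies $\mathcal E$ with $H^{1/2}(\mathbb T;\mathrm{Gr})$, where smooth maps are dense [3]. A smooth complex bundle on the circle is trivial, so a smooth map has the form $I-2G(G^*G)^{-1}G^*$ with $G$ of full rank. Now approximate $G$ by trigonometric polynomials.

**Proposition 2.1.** *A map $Q\in\mathcal E$ is a soliton of speed $v$ and degree $m$ if and only if $\sigma(Q)=\{v\}$ with multiplicity $m$. If $m=1$ and the pole is $z$, the eigenfunction is $c/(x-\bar z)$ for some $c\in\mathbb C^d$.*

The proof is in Appendix A. We write $P^Q$ for the eigenprojection of a soliton $Q$.

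Let $X$ be multiplication by $x$ on $\{f\in L^2_+:xf\in L^2\}$. This operator is closed and symmetric. Its Cayley transform $Z$, multiplication by $(x-i)/(x+i)$, is a unilateral shift of multiplicity $d$. In particular the vectors $Z^je$, with $j\ge0$ and $e\in\ker Z^*=\{c/(x+i):c\in\mathbb C^d\}$, span a dense subspace.

Deficiency indices are stable under bounded perturbations. Hence for bounded self-adjoint $A$,
$$\|(X+A-z)^{-1}\|\le|\operatorname{Im}z|^{-1},\qquad z\in\mathbb C^-,\tag{2.3}$$
and $Z(A)=I-2i(X+A+i)^{-1}$ is an isometry whose range has codimension $d$. If $A_n\to A$ strongly, the resolvent identity shows that $Z(A_n)\to Z(A)$ and $Z(A_n)^*\to Z(A)^*$ strongly.

For localized $U$ put $V=U-U_\infty$ and $V_\pm=\Pi_\pm V$. When $U$ is smooth localized, $|D|U=-i(V_+'-V_-')$ and $UU'+U'U=0$. Equation (1.1) then reads
$$\partial_tU=-(UV_+'+V_-'U).\tag{2.4}$$
Define the skew-symmetric operator $B_Uf=-\Pi_+(Uf'+V_-'f)$ on $H^1_+=H^1\cap L^2_+$. We take the following from [9].

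**Proposition 2.2 (Gérard–Lenzmann).** *For rational $U_0$, equation (1.1) has a global solution with $U-U_\infty\in C^1(\mathbb R;H^s)$ for all $s$. The linear equation $\partial_tf=B_{U(t)}f$ has a unitary propagator $W(t)$ on $L^2_+$, with $W(0)=I$, which preserves $H^1_+$.*

This propagator satisfies
$$W^*T_{U(t)}W=T_{U_0},\qquad W^*XW=X+tT_{U_0},\qquad\|Wf-f\|\le\big(1+E(U_0)^{1/2}\big)|t|\,\|f'\|\tag{2.5}$$
for $f\in H^1_+$. The two identities, also due to Gérard and Lenzmann, include equality of domains. All three statements are verified in Appendix B.

## 3. Conjugation

We first extend (2.5) to the energy space. The existence of the extended flow is not claimed as new: see [10, 15], and in particular the stability principle of [10]. We give a proof because we need the operator $W(t)$.

**Proposition 3.1.** *For $U_0\in\mathcal E$ and $t\in\mathbb R$ there is exactly one pair, consisting of $U(t)\in\mathcal E$ and a unitary $W=W(t)$, that satisfies (2.5). The map $(t,U_0)\mapsto U(t)$ is continuous into $\mathcal E$. It gives a weak solution of (1.1), and $U(t)-U_0\in L^2$.*

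*Proof.* Suppose that $W$ and $\widetilde W$ come from two such pairs. The unitary $R=\widetilde WW^*$ commutes with $Z$, so it preserves $\ker Z^*$ and acts there by a constant matrix. It acts by the same matrix on every $Z^je$, hence on $L^2_+$. Moreover $\|Rf-f\|\le C\|f'\|$, and dilating $f$ gives $R=I$. A Toeplitz operator determines its symbol, so the two pairs agree.

For existence, take rational $U^n_0\to U_0$ in $\mathcal E$ and $t_n\to t$. Let $W_n$ be the corresponding propagators at time $t_n$. The energies are bounded, so along a subsequence $U^n(t_n)\to U_1\in\mathcal E$ in $L^2_{loc}$. By (2.5),
$$Z_n:=W_n^*ZW_n=Z(t_nT_{U^n_0}).$$
The projections $p_n=I-Z_nZ_n^*$ converge strongly to the corresponding projection $p$ for $Z(tT_{U_0})$. All of them have rank $d$, so
$$\|p_n-p\|_{HS}^2=2d-2\operatorname{tr}(pp_n)\to0.$$
For $e\in\ker Z^*$ the sequence $W_n^*e=p_nW_n^*e$ is therefore precompact. Pass to a subsequence along which it converges for all such $e$. Then $W_n^*Z^je=Z_n^jW_n^*e$ converges for every $j$, so $W_n^*$ converges strongly.

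We also have $W_nXW_n^*=X-t_nT_{U^n(t_n)}$. The same argument makes $W_n$ converge strongly along a further subsequence. The limit $W$ is thus unitary, and (2.5) passes to the limit with $U(t)=U_1$; for the second identity one uses resolvents.

By (2.1), $E(U_1)=E(U_0)$, so $U^n(t_n)\to U_1$ in $\mathcal E$. Uniqueness makes the whole sequence converge, and a diagonal argument gives continuity for general data.

Finally, for scalar $\phi\in H^1$, rational solutions satisfy
$$\frac d{dt}\int\phi\,U\,dx=\frac i{4\pi}\iint\frac{(\phi(x)-\phi(y))\,[U(x),U(y)]}{(x-y)^2}\,dx\,dy,$$
where $U$ may be replaced on the left by $U-U_\infty$. For $\phi\in C_c^\infty$ this is the weak form of (1.1), and it passes to the limit. The right side is at most $C\|\phi\|_{\dot H^{1/2}}E(U)^{1/2}$. Testing with the conjugates of the entries of $U(t)-U_0$ gives $\|U(t)-U_0\|^2\le C|t|E(U_0)$, which survives the limit by Fatou's lemma. ∎

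From now on $T=T_{U_0}$, the symbols $K_v$ and $P_v$ refer to $U_0$, and $P_v(t)=W(t)P_vW(t)^*$ is the eigenprojection at time $t$.

## 4. Introducing $\bar\partial$ extensions

The conjugation controls functions of $x$ that are analytic in $\mathbb C^+$. A cutoff to a cone is not analytic, so we extend it off the axis and integrate its $\bar\partial$ derivative, as in the Helffer–Sjöstrand calculus [11].

**Proposition 4.1.** *For real $\chi\in C_c^\infty(\mathbb R)$ and $f\in L^2_+$,*
$$\int\chi(x/t)\,|W(t)f|^2dx\longrightarrow\langle\chi(T)f,f\rangle\qquad(t\to\infty).$$
*In particular, for $v\in\sigma(U_0)$ and $\epsilon>0$,*
$$\big\|\mathbf 1_{\{|x-vt|>\epsilon t\}}P_v(t)\big\|\to0,\tag{4.1}$$
*and $(W(t)f)(\cdot+vt)\rightharpoonup0$ whenever $f\perp K_v$.*

*Proof.* Let $\tilde\chi(x+iy)=(\chi(x)+iy\chi'(x))\rho(y)$, where $\rho$ is an even smooth cutoff equal to $1$ near $0$. Then $|\bar\partial\tilde\chi|\le C|y|$. The Cauchy–Pompeiu formula and reflection symmetry give
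$$\chi(s)=\frac2\pi\operatorname{Re}\int_{\mathbb C^-}\frac{\bar\partial\tilde\chi(z)}{s-z}\,dA(z).$$
By (2.5),
$$\int\chi(x/t)|W(t)f|^2dx=\frac2\pi\operatorname{Re}\int_{\mathbb C^-}\bar\partial\tilde\chi(z)\,\big\langle(t^{-1}X+T-z)^{-1}f,f\big\rangle\,dA(z).$$
The integrand is uniformly bounded by (2.3). For $g\in D(X)$,
$$(t^{-1}X+T-z)^{-1}(T-z)g-g=-t^{-1}(t^{-1}X+T-z)^{-1}Xg\to0 .$$
Since $(T-z)D(X)$ is dense, the resolvent converges strongly to $(T-z)^{-1}$. Dominated convergence proves the first assertion.

For the others, take $0\le\chi\le1$, equal to $1$ near $v$ and supported close to $v$. The convergence in (4.1) is in norm because $K_v$ has finite dimension. ∎

The second extension is that of the map $U$ itself. For $f\in L^2_+$ put
$$\kappa(f)=\sup_{z\in\mathbb C^+}(\operatorname{Im}z)^{1/2}|f(z)|,$$
so that $\kappa(f)\le\|f\|$.

**Lemma 4.2.** *For $U\in\mathcal E$ and $f\in L^2_+$, we have $\|H_Uf\|^2\le C\,E(U)\,\kappa(f)\,\|f\|$.*

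*Proof.* Let $M(x)=\sup_{y>0}|f(x+iy)|$. The maximal theorem gives $\|M\|\le C\|f\|$. Hence
$$\int_{\mathbb C^+}|f|^4dA\le\int_{\mathbb R}\int_0^\infty\min\Big(M(x)^4,\frac{\kappa(f)^4}{y^2}\Big)dy\,dx=2\kappa(f)^2\|M\|^2\le C\kappa(f)^2\|f\|^2.\tag{4.2}$$
In particular $\|f\|_{L^4(\mathbb C^+)}\le C\|f\|$, and likewise for $L^2_-$ on $\mathbb C^-$.

Let $F$ be a Hermitian Schwartz function and $\tilde F$ its harmonic extension, so that $\|\bar\partial\tilde F\|_{L^2(\mathbb C^+)}\le C\|F\|_{\dot H^{1/2}}$. Suppose that $f\in L^2_+$ and $h\in L^2_-$ have Fourier transforms in $C_c^\infty(\mathbb R\setminus\{0\})$. Stokes' theorem gives
$$\int_{\mathbb R}h^*Ff\,dx=2i\int_{\mathbb C^+}h(\bar z)^*\,\bar\partial\tilde F(z)\,f(z)\,dA(z).$$
Hölder's inequality now yields $\|H_Ff\|\le C\|F\|_{\dot H^{1/2}}\|f\|_{L^4(\mathbb C^+)}$. By density and (2.1), this holds for $F=U$ and all $f\in L^2_+$. Apply (4.2). ∎

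## 5. Removing the solitons from the solution

Fix $t_n\to\infty$ and put $U_n=U(t_n)$. We extract bubbles in the spirit of [2, 6], but we count eigenfunctions instead of energy.

For $z=a+i\lambda\in\mathbb C^+$, set
$$U^z(x)=U(a+\lambda x),\qquad\Gamma_zf(x)=\lambda^{1/2}f(a+\lambda x).$$
The unitary $\Gamma_z$ conjugates $T_U$ and $H_U$ to $T_{U^z}$ and $H_{U^z}$.

A *frame* is a sequence $z_n=a_n+i\lambda_n$ in $\mathbb C^+$. Two frames are *orthogonal* if their hyperbolic distance tends to infinity, and then $\Gamma_{z_n}\Gamma_{z_n'}^*\rightharpoonup0$. If they are not orthogonal, a subsequence of these operators converges strongly to a unitary. If $U_n^{z_n}\to Q$ in $L^2_{loc}$ and $Q$ is not constant, we call $Q$ the *bubble* of the frame.

**Lemma 5.1.** *Every bubble $Q$ is a soliton. Its speed $v$ lies in $\sigma(U_0)$, its frame satisfies $z_n/t_n\to v$, and*
$$\Gamma_{z_n}P_v(t_n)\Gamma_{z_n}^*\to P^Q\quad\text{strongly}.\tag{5.1}$$

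*Proof.* The operators $\Gamma_{z_n}T_{U_n}\Gamma_{z_n}^*$ all have the spectrum of $T$, and they converge strongly to $T_Q$. The continuous functional calculus shows that $\sigma(Q)\subset\sigma(U_0)$. It also shows that for each $w\in\sigma(U_0)$, the projection $\Gamma_{z_n}P_w(t_n)\Gamma_{z_n}^*$ converges strongly to the projection onto $\ker(T_Q-w)$.

Since $E(Q)>0$, the set $\sigma(Q)$ is not empty. Let $v$ be any of its elements and $f\neq0$ an eigenfunction. Then $(I-P_v(t_n))\Gamma_{z_n}^*f\to0$, and (4.1) gives
$$\int_{|a_n+\lambda_ny-vt_n|>\epsilon t_n}|f(y)|^2dy\to0\qquad\text{for every }\epsilon>0 .$$
A nonzero Hardy function vanishes only on a null set. So for large $n$ the interval $\{y:|a_n+\lambda_ny-vt_n|\le\epsilon t_n\}$ contains both $0$ and $1$. It follows that $z_n/t_n\to v$.

This limit determines $v$, so $\sigma(Q)$ has only one element. Proposition 2.1 finishes the proof. ∎

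**Proposition 5.2.** *Let $v\in\sigma(U_0)$. Bubbles of speed $v$ on pairwise orthogonal frames have total degree at most $m_v$. Along a subsequence there is such a family of total degree exactly $m_v$.*

*Proof.* Let $Q^j$ be bubbles of speed $v$ on orthogonal frames $z_n^j$. Apply $\Gamma_{z_n^j}^*$ to an orthonormal basis of $\operatorname{ran}P^{Q^j}$, for each $j$. The resulting vectors are asymptotically orthonormal. By (5.1), their distance from the $m_v$-dimensional space $\operatorname{ran}P_v(t_n)$ tends to zero. This proves the upper bound.

Suppose that a family, possibly empty, has total degree less than $m_v$. We show how to enlarge it. Choose unit vectors $f_n\in\operatorname{ran}P_v(t_n)$ orthogonal to all the spaces $\Gamma_{z_n^j}^*\operatorname{ran}P^{Q^j}$. Since $\|H_{U_n}f_n\|^2=1-v^2$, Lemma 4.2 gives points $z_n$ with
$$|(\Gamma_{z_n}f_n)(i)|=\lambda_n^{1/2}|f_n(z_n)|\ge c>0 .$$
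Along a subsequence, $\Gamma_{z_n}f_n\rightharpoonup f\ne0$ and $U_n^{z_n}\to Q$ in $L^2_{loc}$. Strong convergence of the self-adjoint operators gives $T_Qf=vf$. So $Q$ is not constant, and it is a bubble of speed $v$.

The new frame is orthogonal to each $z_n^j$. Otherwise a subsequence of $\Gamma_{z_n^j}f_n$ would have a nonzero weak limit. That limit would lie in $\ker(T_{Q^j}-v)$ and would also be orthogonal to it, which is impossible.

Each enlargement raises the total degree, so the process reaches $m_v$ in finitely many steps. ∎

**Proposition 5.3.** *Let $Q^j$ be bubbles of speed $v$ on orthogonal frames $a_n^j+i\lambda_n^j$, with total degree $m_v$. Put $S_n(x)=\sum_jQ^j((x-a_n^j)/\lambda_n^j)$. Then*
$$\|H_{U_n}P_v(t_n)-H_{S_n}\|_{HS}\to0 .$$

*Proof.* We have $H_{S_n}=\sum_jh_n^j$, where $h_n^j=\Gamma_{z_n^j}^*H_{Q^j}\Gamma_{z_n^j}$. Each $H_{Q^j}$ has finite rank. Orthogonality of the frames therefore gives $\langle h_n^j,h_n^l\rangle_{HS}\to0$ for $j\ne l$. By (5.1) and strong convergence of the Hankel operators,
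$$\langle H_{U_n}P_v(t_n),h_n^j\rangle_{HS}\to\langle H_{Q^j}P^{Q^j},H_{Q^j}\rangle_{HS}=E(Q^j).$$
The squared norm in question thus tends to $m_v(1-v^2)-\sum_jE(Q^j)$, which is zero by (1.2). ∎

## 6. Long time asymptotics for half-wave maps

### 6.1. Data of finite energy

*Proof of Theorem 1.1.* Fix $v$. To a finite family of solitons of speed $v$ and total degree $m_v$, with sum $S$, assign the number
$$\|H_{U(t)}P_v(t)-H_S\|_{HS}+\max_z|z/t-v|+e^{-\varrho}.$$
Here $z$ runs over the poles of the family. The number $\varrho$ is the least hyperbolic distance between poles of different members, with $\varrho=\infty$ if there is only one member. Let $\delta_v(t)$ be the infimum over all families.

By Lemma 5.1 and Propositions 5.2 and 5.3, every sequence $t_n\to\infty$ has a subsequence along which $\delta_v(t_n)\to0$. Hence $\delta_v(t)\to0$. Let $Q_v(t)$ be the sum of a family that comes within $1/t$ of the infimum. Part a follows; poles belonging to different speeds separate because $z/t\to v$. We also obtain
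$$\|H_{U(t)}P_v(t)-H_{Q_v(t)}\|_{HS}\to0,\tag{6.1}$$
and (1.4) follows from (2.1) and (2.2).

Finally, choose finite sets $F_j$ increasing to $\sigma(U_0)$. The right side of (1.4) tends to zero with $j$. It suffices to take $F(t)=F_{j(t)}$ with $j(t)\to\infty$ slowly enough. ∎

### 6.2. Localized data

Here we pass to the limit in an explicit formula in a moving frame, as in [9, 5], treating each eigenspace as one block.

The adjoint $X^*$ acts as $i\partial_\xi$ on the functions with $\hat f\in H^1(\mathbb R_+)$. On this domain put $\ell(f)=\hat f(0^+)$. Integration by parts gives
$$xf=X^*f+\frac i{2\pi}\ell(f),\qquad\operatorname{Im}\langle X^*f,f\rangle=-\frac{|\ell(f)|^2}{4\pi},\qquad\big((X^*-z)f\big)(z)=\frac{\ell(f)}{2\pi i}\quad(z\in\mathbb C^+).\tag{6.2}$$

By (2.5), $W=W(t)$ preserves $D(X^*)$ and $W^*X^*W=X^*+tT$. Let $\chi_\epsilon=(1-i\epsilon x)^{-1}$. For $c\in\mathbb C^d$ we have $\langle f,\chi_\epsilon c\rangle\to c^*\ell(f)$, while $\|\chi_\epsilon'\|\to0$. The inequality in (2.5) then gives $\ell(Wf)=\ell(f)$. Consequently
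$$\big(W(t)(X^*+tT-z)g\big)(z)=\frac{\ell(g)}{2\pi i},\qquad g\in D(X^*),\ z\in\mathbb C^+.\tag{6.3}$$
This is a form of the explicit formula of [9].

**Lemma 6.1.** *Let $U_0=U_\infty+V$ be localized, and let $v\in\sigma(U_0)$.*

*a. $T$ preserves $D(X^*)$, and $(X^*T-TX^*)f=\frac i{2\pi}V_+\ell(f)$.*

*b. $K_v\subset D(X^*)$, and $(U_\infty-v)\ell(f)=-\int Vf\,dx$ for $f\in K_v$.*

*c. All eigenvalues of $A_v=P_vX^*|_{K_v}$ lie in $\mathbb C^-$.*

*Proof.* By (6.2), $xVf=VX^*f+\frac i{2\pi}V\ell(f)$ lies in $L^2$. Applying $\Pi_+$ proves a.

For b, let $h\in D(X^*)$ and $f=(T-\zeta)^{-1}h$, with $\zeta$ on a small circle about $v$. On $\mathbb R_+$,
$$(U_\infty-\zeta)\hat f=\hat h-\widehat{Vf}.$$
Since $Vf\in L^1$, the function $\hat f$ is bounded, uniformly in $\zeta$. Let $\tau_\eta$ be the left shift $\hat f(\xi)\mapsto\hat f(\xi+\eta)$ on $L^2_+$. Then
$$(\tau_\eta T-T\tau_\eta)f=\tau_\eta\Pi_+\big(V\,\mathbf 1_{[0,\eta]}(D)f\big),$$
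which has norm at most $\eta\|V\|\,\|\hat f\|_{L^\infty}$. Also $\|\tau_\eta h-h\|=O(\eta)$. Thus $(T-\zeta)(\tau_\eta f-f)=O(\eta)$, and so $\tau_\eta f-f=O(\eta)$.

Integrating over the circle gives $\|(\tau_\eta-I)P_vh\|=O(\eta)$, that is, $P_vh\in D(X^*)$. As $D(X^*)$ is dense and $K_v$ has finite dimension, $K_v=P_vD(X^*)\subset D(X^*)$. The identity in b is the Fourier transform of $Tf=vf$ at $\xi=0^+$.

For c, (6.2) places the eigenvalues in the closed lower half-plane. If $A_vf=\mu f$ with $\mu$ real, then $\ell(f)=0$. Part a shows that $X^*f\in K_v$. So $xf=X^*f=\mu f$, and $f=0$. ∎

*Proof of Theorem 1.2.* Let $f\in K_v$, $z\in\mathbb C^+$ and $g=(A_v-z)^{-1}f$. Then $(X^*-z)g=f+r$ with $r\perp K_v$. Formula (6.3) at the point $z+vt$ reads
$$\big(W(t)(f+r)\big)(z+vt)=\frac{\ell(g)}{2\pi i}.$$
The contribution of $r$ tends to zero by Proposition 4.1. Hence $(W(t)f)(\cdot+vt)$ converges weakly to the function
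$$(\Omega_vf)(z)=\frac1{2\pi i}\,\ell\big((A_v-z)^{-1}f\big),\qquad\widehat{\Omega_vf}(\xi)=\ell(e^{-i\xi A_v}f)\quad(\xi>0).\tag{6.4}$$
By (6.2),
$$\frac d{d\xi}\|e^{-i\xi A_v}f\|^2=-\frac1{2\pi}|\ell(e^{-i\xi A_v}f)|^2.$$
Integrating and using Lemma 6.1c, we get $\|\Omega_vf\|=\|f\|$. The convergence is therefore strong.

By Proposition 3.1, $V(t)=U(t)-U_\infty$ lies in $L^2$. Conjugate the identity of Lemma 6.1a by $W(t)$ and compare it with the same identity for $U(t)$. Since $\ell W=\ell$ and $\ell$ is onto, we find $V_+(t)=W(t)V_+(0)$, column by column. Thus
$$V_+(t,\cdot+vt)\rightharpoonup q_v:=\Omega_vP_vV_+(0),$$
and by compactness $U(t,\cdot+vt)\to Q_v:=U_\infty+q_v+q_v^*$ in $L^2_{loc}$.

The kernel of $T_{Q_v}-v$ contains $\Omega_vK_v$, which has dimension $m_v$. By Lemma 5.1 and Proposition 5.2, $Q_v$ is a soliton of speed $v$ and degree $m_v$. Proposition 5.3, applied to the single frame $vt_n+i$, gives (6.1) with $Q_v(t)=Q_v(\cdot-vt)$. This yields the conclusions of Theorem 1.1.

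It remains to treat the $L^2$ norm. If $h\in\ker H_{U_0}$, then $V(0)h\in L^1\cap L^2_+$ has integral zero. So the columns of $V_+(0)$ lie in $\bigoplus_vK_v$. The strong convergence above then gives
$$\Big\|V_+(t)-\sum_{v\in F}q_v(\cdot-vt)\Big\|^2\to\sum_{v\notin F}\|P_vV_+(0)\|^2 .$$
Choose $F(t)$ as before. ∎

### 6.3. Generic data

Let $J$ be an open interval with rational endpoints and $\bar J\subset(-1,1)$. Let $\mathcal O_J$ be the set of $U$ for which $T_U$ has exactly one eigenvalue in $\bar J$, counted with multiplicity, and this eigenvalue lies in $J$. This set is open and invariant under the flow.

For $U\in\mathcal O_J$ with unit eigenfunction $f$, define $\Lambda(U)>0$ by
$$\|f(\cdot+i\Lambda(U))\|^2=\tfrac12 .$$
The function $\Lambda$ is continuous, and it equals the width when $U$ is a soliton of degree one. For localized $U_0\in\mathcal O_J$, (6.2) and the strong convergence to (6.4) give
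$$\Lambda(U(t))\to y(U_0):=\frac{|\ell(f)|^2}{4\pi}>0 .\tag{6.5}$$
The next lemma, proved in Appendix C, shows that this limiting width is nowhere continuous.

**Lemma 6.2.** *There is $q>1$, depending only on $J$ and $d$, with the following property. Every neighborhood in $\mathcal E^\infty$ of a smooth localized $U\in\mathcal O_J$ contains smooth localized maps $U^\pm\in\mathcal O_J$ with $y(U^+)\ge q\,y(U)$ and $y(U^-)\le y(U)/q$.*

*Proof of Theorem 1.3.* We work in either of the two spaces. The sets
$$\mathcal G^\pm_{J,n}=\{U_0\in\mathcal O_J:\ \Lambda(U(t))^{\pm1}>n\text{ for some }t>n\}$$
are open by Proposition 3.1. Smooth localized maps are dense. Iterating Lemma 6.2 and using (6.5), we see that each $\mathcal G^\pm_{J,n}$ is dense in $\mathcal O_J$.

Adjoin to $\mathcal G^\pm_{J,n}$ the interior of the complement of $\mathcal O_J$, and intersect over $J$, $n$ and the sign. By Baire's theorem the result is a dense $G_\delta$. If one of its elements has a simple eigenvalue $v$, it belongs to $\mathcal O_J$ for some $J\ni v$. Then $\Lambda(U(t))$ has lower limit $0$ and upper limit $\infty$.

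Let $Q_v(t)$ be any choice satisfying Theorem 1.1. By part a and Proposition 2.1, its eigenfunction concentrates in every cone about the speed $v$. So $P_w(t)P^{Q_v(t)}\to0$ for $w\ne v$, by (4.1). With (2.2) this gives
$$\langle H_{U(t)}(I-P_v(t)),H_{Q_v(t)}\rangle_{HS}\to0.$$
Hence (1.4) with $F=\{v\}$ implies (6.1). Multiplying each operator in (6.1) on the left by its adjoint, we obtain $\|P_v(t)-P^{Q_v(t)}\|\to0$. After rescaling, this shows that $\Lambda(U(t))/\lambda_v(t)\to1$, which proves the statement about widths.

Finally, choose $t_n\to\infty$ with $\Lambda(U(t_n))\to0$. Proposition 5.2 gives a bubble $Q$ of speed $v$ along a subsequence. By (5.1), the scale $\lambda_n$ of its frame is comparable to $\Lambda(U(t_n))$, so $\lambda_n\to0$. Lower semicontinuity gives
$$\liminf_n\lambda_n^{s-1/2}\|U(t_n)\|_{\dot H^s}\ge\|Q\|_{\dot H^s}>0,$$
and the last assertion follows. ∎

## Appendix A. Maps with a single eigenvalue

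*Proof of Proposition 2.1.* Let $Q$ have the form (1.3). We may take $R=I$. Then
$$H_Q(f_1,f_2,f_3)=\big(0,\sqrt{1-v^2}\,\Pi_-(\Theta^*f_1),0\big).$$
So $(\ker H_Q)^\perp$ consists of the vectors $(f_1,0,0)$ with $f_1\in L^2_+\ominus\Theta L^2_+$, and $T_Q=v$ there. The dimension of this space is the number of zeros of $\det\Theta$ in $\mathbb C^+$. If there is one zero $z$, the space is spanned by $c/(x-\bar z)$ with $\Theta(z)^*c=0$.

Conversely, suppose that $\sigma(Q)=\{v\}$. Then $K=\ker(T_Q-v)=\operatorname{ran}H_Q^*$ has finite dimension. By Kronecker's theorem [14], $Q=Q_\infty+V_++V_+^*$ is rational.

Fix $\zeta\in\mathbb C^+$. The kernel of $H_Q$ is invariant under multiplication by $(x-\bar\zeta)^{-1}$. So $K$ is invariant under the adjoint operation
$$f\mapsto f_\zeta=\frac{f-f(\zeta)}{x-\zeta}.$$
For $c\in\mathbb C^d$ we also have
$$H_Q^*\frac c{x-\zeta}=\Pi_+\frac{(Q-v)c}{x-\zeta}=\frac{V_+(x)-V_+(\zeta)}{x-\zeta}\,c .\tag{A.1}$$

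Let $L\subset\mathbb C^d$ be the span of all values $f(\zeta)$ with $f\in K$ and $\zeta\in\mathbb C^+$. For $f\in K$, both $(Q-v)f/(x-\zeta)$ and $(Q-v)f_\zeta$ lie in $L^2_-$. Subtracting, we see that (A.1) vanishes for $c=f(\zeta)$. Since $V_+(\infty)=0$, it follows that $V_+$ annihilates $L$. For arbitrary $c$, the function (A.1) belongs to $K$, so the range of $V_+$ lies in $L$.

In the splitting $L\oplus L^\perp$ we therefore have
$$Q=\begin{pmatrix}A&b\\b^*&D_1\end{pmatrix},$$
with $A$ and $D_1$ constant, and $b$ rational and analytic in $\mathbb C^+$. The first component of $T_Qf=vf$ gives $A=vI$. The relation $Q^2=I$ becomes
$$bb^*=(1-v^2)I,\qquad b^*b=I-D_1^2,\qquad b(D_1+v)=0.$$
Thus $b/\sqrt{1-v^2}$ maps the fixed space $L'=\operatorname{ran}(I-D_1^2)$ unitarily onto $L$, and $D_1=-v$ on $L'$. On $L^\perp\ominus L'$ we have $b=0$ and $D_1^2=I$. This is (1.3). ∎

For such $Q$, block multiplication and $(b^*b)'=0$ give $QV_+'+V_-'Q=vQ'$. By (2.4), $Q(x-vt)$ solves (1.1).

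## Appendix B. Details of calculations for the Lax pair

We verify (2.5) for rational solutions. Let $f\in H^1_+$ and $g=H_Uf$. Since $V_+'f\in L^2_+$, we have $\Pi_-(Uf'+V_-'f)=g'$. Using $U^2=I$ and $\Pi_+(V_-'g)=0$, we find
$$B_UT_Uf=-\Pi_+(f'+UU'f+V_-'Uf-Ug'),\qquad T_UB_Uf=-\Pi_+(f'+UV_-'f-Ug').$$
By (2.4) the difference is $T_{\partial_tU}f$. This Lax equation gives the first identity, and hence conservation of energy.

Next let $r_\epsilon=x/(1-i\epsilon x)$. Then
$$[r_\epsilon,B_U]f=T_U(r_\epsilon'f)+\Pi_+(r_\epsilon g')=T_U(r_\epsilon'f)+\frac{\epsilon^{-2}g'(-i/\epsilon)}{x+i/\epsilon}.$$
The last term has norm at most
$$C\epsilon^{-3/2}\int|\xi|e^{-|\xi|/\epsilon}|\hat g(\xi)|\,d\xi,$$
which is bounded by $C\|f\|$ and tends to zero with $\epsilon$. So the commutator is uniformly bounded on $L^2_+$ and converges strongly to $T_U$. Therefore
$$W^*r_\epsilon W-r_\epsilon=\int_0^tW(s)^*[r_\epsilon,B_{U(s)}]W(s)\,ds\longrightarrow tT_{U_0}\quad\text{strongly}.$$
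A function $f$ lies in $D(X)$ exactly when $\|r_\epsilon f\|$ stays bounded, and then $r_\epsilon f\to Xf$. This proves the second identity, including equality of domains.

On the Fourier side, the map $f'\mapsto\Pi_+(V_-'f)$ has kernel
$$\frac{(\xi-\eta)\hat V(\xi-\eta)}{2\pi\eta},\qquad0<\xi<\eta.$$
Its squared Hilbert–Schmidt norm is $\frac1{4\pi^2}\int_0^\infty\zeta|\hat V(-\zeta)|^2d\zeta=E(U)$. Thus $\|B_Uf\|\le(1+E(U)^{1/2})\|f'\|$. Since $\partial_tW^*f=-W^*B_Uf$ and $\|Wf-f\|=\|f-W^*f\|$, the inequality in (2.5) follows.

## Appendix C. Details of calculations for the limiting width

*Proof of Lemma 6.2.* Write $U=U_\infty+V$. Let $f$ be the unit eigenfunction with eigenvalue $v\in J$, and let $p=\ell(f)\neq0$. Pairing Lemma 6.1a with $f$ gives $p^*\int Vf=0$. By Lemma 6.1b, $p^*(U_\infty-v)p=0$. So the components $p_\pm$ of $p$ in the eigenspaces $U_\infty=\pm1$ satisfy $|p_\pm|^2=\frac12(1\pm v)|p|^2$.

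Put $e_\pm=p_\pm/|p_\pm|$ and $\Sigma=e_+e_-^*+e_-e_+^*$. This Hermitian matrix anticommutes with $U_\infty$, and
$$p^*\Sigma p=\sqrt{1-v^2}\,|p|^2.\tag{C.1}$$

**The perturbation.** Let $\mathcal A$ be the Wiener algebra, with norm $\frac1{2\pi}\|\hat F\|_{L^1}$. The projections $\Pi_\pm$ are contractions on it. Choose $0\le\omega\in C_c^\infty(0,\infty)$ with $\int\omega=1$, and set
$$a(x)=\int_0^\infty\omega(\xi)\sin(x\xi)\,d\xi .$$
Then $\|a\|_{\mathcal A}=1$, $a(0)=0$ and $(\Pi_-a)(0)=i/2$. We can make $\|a\|_{\dot H^{1/2}}$ arbitrarily small by taking $\omega$ close to $(\xi\log M)^{-1}\mathbf 1_{[1,M]}$ with $M$ large.

For small real $\delta$ and large $L$, define
$$R=e^{-i\delta a\Sigma},\qquad G=RU_\infty R^*,\qquad U_L(x)=R(x/L)U(x)R(x/L)^*=G(x/L)+V_L(x).$$
Each $U_L$ is smooth localized. As $L\to\infty$, $V_L\to V$ in every $H^s$. The function $G(\cdot/L)-U_\infty$ tends to zero locally uniformly and in $\dot H^j$ for $j\ge1$, and its $\dot H^{1/2}$ seminorm is at most $C\|a\|_{\dot H^{1/2}}$. Once $\omega$ is suitably fixed, $U_L$ therefore lies in the given neighborhood and in $\mathcal O_J$ for all large $L$.

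Let $v_L\in J$ and $f_L$ be its eigenvalue and unit eigenfunction. Since $(T_{U_L}-v)f\to0$, we have $v_L\to v$ and, after adjusting phases, $f_L\to f$ in $L^2$.

**A small-norm factorization.** In $\mathcal A$ we have $G-U_\infty=2i\delta aU_\infty\Sigma+O(\delta^2)$. For $w\in\bar J$ and small $\delta$, the equation
$$n=-\Pi_-\big[(I+n)(G-U_\infty)\big](U_\infty-w)^{-1}$$
is solved in $\Pi_-\mathcal A$ by a Neumann series, continuously in $w$. The function $N_w=I+n$ is bounded and analytic in $\mathbb C^-$, and
$$N_w(G-w)\in U_\infty-w+\Pi_+\mathcal A,\qquad N_w(0)=I+\delta U_\infty\Sigma(U_\infty-w)^{-1}+O(\delta^2).\tag{C.2}$$
The smallness required of $\delta$ and the error constants depend only on $J$ and $d$.

Multiply the relation $(U_L-v_L)f_L\in L^2_-$ by $N_{v_L}(x/L)$, and evaluate the Fourier transform as $\xi\to0^+$. The term from $\Pi_+\mathcal A$ in (C.2) contributes a convolution over $[0,\xi]$ with the bounded function $\hat f_L$, and this tends to zero. Hence
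$$(U_\infty-v_L)\ell(f_L)=-\int N_{v_L}(x/L)V_Lf_L\,dx .$$
As $L\to\infty$, the right side tends to $-N_v(0)\int Vf=N_v(0)(U_\infty-v)p$. Since $(U_\infty-v)^{-1}=(U_\infty+v)/(1-v^2)$,
$$\lim_{L\to\infty}\ell(f_L)=p+\frac\delta{1-v^2}(\Sigma+vU_\infty\Sigma)p+O(\delta^2)|p|.$$
The matrix $U_\infty\Sigma$ is skew-Hermitian, so (C.1) gives
$$\lim_{L\to\infty}\frac{y(U_L)}{y(U)}=1+\frac{2\delta}{\sqrt{1-v^2}}+O(\delta^2).$$
Take $\delta=\pm\delta_0$, with $\delta_0>0$ small depending only on $J$ and $d$, and then take $L$ large. The lemma follows with $q=1+\delta_0$. ∎
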